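\documentclass[a4paper,11pt]{article}

\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumitem}
\usepackage{a4wide}
\usepackage{hyperref}

\numberwithin{equation}{section}
\allowdisplaybreaks

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{definition}[proposition]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Cs}[1]{\mathbf{C}^{#1}}
\newcommand{\BV}{\mathbf{BV}}
\newcommand{\Lone}{\mathbf{L}^1}
\newcommand{\Lloc}{\mathbf{L}^1_{\mathbf{loc}}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Am}{\mathbb{A}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\oi}[1]{\mathopen]#1\mathclose[}
\DeclareMathOperator{\tv}{TV}
\DeclareMathOperator{\sgn}{sgn}

\title{A Sharp Criterion for the Well Posedness of\\
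  Non Conservative Hyperbolic Systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
  \noindent Consider a strictly hyperbolic system in non conservative
  form, with genuinely nonlinear or linearly degenerate fields, whose
  shocks are defined by a smooth family of paths in the sense of Dal
  Maso, LeFloch and Murat. We determine when it generates an
  $\Lone$--Lipschitz semigroup consistent with its Riemann solver. This
  happens if and only if, along weak shocks, the jump relation differs
  from that of straight segments only at third order. In this case,
  solutions with small total variation are unique under the sole Lax
  inequalities. Without this condition uniqueness can fail, too: in a
  $3\times3$ example, arbitrarily small data admit a continuum of Lax
  admissible solutions with small total variation.
\end{abstract}

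\section{Introduction}

Two superposed layers of shallow water on a flat bottom are governed by
\begin{equation}
  \label{eq:layers}
  \left\{
    \begin{array}{l@{\qquad}l}
      \partial_t h_1+\partial_x m_1=0,
      & \partial_t m_1+\partial_x\Bigl(\dfrac{m_1^2}{h_1}+\dfrac g2\,h_1^2\Bigr)
        =-g\,h_1\,\partial_x h_2,
      \\[8pt]
      \partial_t h_2+\partial_x m_2=0,
      & \partial_t m_2+\partial_x\Bigl(\dfrac{m_2^2}{h_2}+\dfrac g2\,h_2^2\Bigr)
        =-\varrho\,g\,h_2\,\partial_x h_1,
    \end{array}
  \right.
\end{equation}
see~\cite{CLMP}. The $j$--th layer has thickness $h_j$ and discharge
$m_j$, while $g$ is gravity and $\varrho$ is the ratio of the
densities. Across a bore, each right hand side multiplies a step
function by a Dirac mass.

Thus, \eqref{eq:layers} is an instance of
\begin{equation}
  \label{eq:sys}
  \partial_t u+A(u)\,\partial_x u=0
\end{equation}
with a matrix $A$ that is not a Jacobian. Extending the product of
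Volpert~\cite{Volpert}, Dal Maso, LeFloch and Murat~\cite{DLM} give a
meaning to~\eqref{eq:sys} by choosing, for every pair of states, a path
$\phi(\cdot\,;u^-,u^+)$ from $u^-$ to $u^+$. A jump with speed $s$ must
then satisfy
\begin{equation}
  \label{eq:paths}
  s\,(u^+-u^-)=\int_0^1A(\phi)\,\partial_\theta\phi\dd\theta\,.
\end{equation}
This definition also underlies the path conservative numerical
schemes~\cite{CLMP,Pares}.

LeFloch and Liu~\cite{LeFlochLiu} proved in 1993 that solutions exist
globally for data with small total variation, see
also~\cite[\S~6]{LeFloch}. Whether they are unique and stable has, to our
knowledge, remained open. The $\Lone$ estimates
in~\cite{BLY,HuLeFloch,LiuYang} and the uniqueness theorems
in~\cite{BDL,BG} concern conservation laws. Baiti, LeFloch and
Piccoli~\cite{BLP} obtain a uniqueness result for~\eqref{eq:sys}, but
they \emph{assume} that a continuous semigroup exists. Bianchini and
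Bressan~\cite{BB} do construct a Lipschitz semigroup for~\eqref{eq:sys},
but its shocks are dictated by the viscosity $\eps\,\partial^2_{xx}u$ and
cannot be prescribed.

Colombo, Guerra and Holle~\cite{CGH} establish well posedness when the
non conservative products are located at the stationary jumps of a given
coefficient. They take as the primary datum the \emph{defect} $\Xi$ in
the jump relation, absorb it in a weighted $\Lone$ functional and identify
the solutions by the local integral conditions of~\cite{Bressan95}. We
carry this approach over to defects that travel with the shocks of the
solution. To this aim, we write~\eqref{eq:paths} as
\begin{equation}
  \label{eq:RH}
  s\,(u^+-u^-)=\bar A(u^-,u^+)\,(u^+-u^-)+\Xi(u^-,u^+)\,,
\end{equation}
where $\bar A(u^-,u^+)$ is the average of $A$ on the segment from $u^-$ to
$u^+$. In~\cite{CGH}, the first order part of the defect determines the
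equation in the smooth regions. Here that part vanishes, and well
posedness is decided by the second order part
\begin{equation}
  \label{eq:b}
  b_i(u)=\lim_{\sigma\to0}\frac{1}{\sigma^2}\;
  \Xi\bigl(u,u+\sigma\,r_i(u)\bigr)\,,
\end{equation}
$r_i$ being the $i$--th eigenvector of $A$.

Theorem~\ref{thm:iff} states that a Lipschitz semigroup exists if and only
if $b_i\equiv0$ in all genuinely nonlinear families. Under this
condition, by Theorem~\ref{thm:uniq}, every Lax admissible solution with
small total variation is one of its orbits. Theorem~\ref{thm:non} shows
that the uniqueness question has a negative answer for general paths.

The reason is seen when two shocks of size $\sigma$ merge. In a
conservation law they emit waves of size $\OO(\sigma^3)$, whereas a
quadratic defect can produce waves of size $\sigma^2$. Displacing one of
the two shocks by $\xi$ changes the merging time by about $\xi/\sigma$.
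The emitted waves then carry an $\Lone$ perturbation of order
$\sigma\,\xi$, comparable to the incoming one, and this effect can be
repeated at every scale.

\medskip

Both sides of the criterion occur in applications. Segments give
$\Xi=0$, so that with these paths~\eqref{eq:layers} is well posed near
every state where it is strictly hyperbolic and genuinely nonlinear. On
the other hand, take the model problem
\begin{displaymath}
  \partial_t h+\partial_x m=0\,,\qquad
  \partial_t m+\partial_x(m^2/h)+m\,h\,\partial_x h=0
\end{displaymath}
with the paths that vary first $h$ and then $m$, see~\cite{CLMP}. Then
$\Xi=\bigl(0,-\Delta m\,\Delta h\,(\frac12h^-+\frac13\Delta h)\bigr)$. At
$(h,m)=(1,1)$, in the normalization of Section~\ref{sec:main}, one finds
$b_1=0$, $r_2=(\frac25,\frac45)$, $b_2=(0,-\frac4{25})$ and
$l_2\cdot b_2=-\frac15$. All our hypotheses hold near this state, and no
Lipschitz semigroup exists there.

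\section{Hypotheses and Main Theorems}
\label{sec:main}

We work in a ball $\Omega\subset\R^n$ centered at the origin, whose radius
is reduced whenever necessary. $\BV$ functions of one variable are taken
left continuous, $\Delta u(x)=u(x+)-u(x-)$ and
$\|u\|_{\BV}=\sup|u|+\tv(u)$. Piecewise constant functions have finitely
many jumps. We do not require data to be integrable, so that $\Lone$
distances may be infinite.

On the matrix $A$ we assume:
\begin{enumerate}[label=\textbf{(A.\arabic*)}]
\item\label{A1} $A\in\Cs\infty(\Omega;\R^{n\times n})$;
\item\label{A2} $A(u)$ has real eigenvalues
  $\lambda_1(u)<\dots<\lambda_n(u)$, with dual bases $r_i(u)$, $l_i(u)$ of
  right and left eigenvectors;
\item\label{A3} for each $i$, the $i$--th field is genuinely nonlinear,
  normalized by $D\lambda_i\,r_i\equiv1$, or linearly degenerate, i.e.,
  $D\lambda_i\,r_i\equiv0$.
\end{enumerate}
Set $\chi_i=D\lambda_i\,r_i\in\{0,1\}$ and let $\sigma\mapsto R_i(\sigma)(u)$
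be the flow of $r_i$. On the defect we assume:
\begin{enumerate}[label=\textbf{($\mathbf\Xi$.\arabic*)}]
\item\label{X1} $\Xi\in\Cs\infty(\Omega\times\Omega;\R^n)$ and
  $\Xi(u^-,u^+)=\OO(|u^+-u^-|^2)$;
\item\label{X2} if $\chi_i=1$, then $|l_i\cdot b_i|<1/2$, with $b_i$ as
  in~\eqref{eq:b};
\item\label{X3} if $\chi_i=0$, then~\eqref{eq:RH} holds with
  $u^+=R_i(\sigma)(u^-)$ and $s=\lambda_i(u^-)$.
\end{enumerate}
Condition~\ref{X1} holds for every \emph{smooth family of paths}. By this
we mean that $(u^-,u^+)\mapsto\phi(\cdot\,;u^-,u^+)$ is a $\Cs\infty$ map
into the Lipschitz functions on $[0,1]$, with $\phi(\cdot\,;u,u)\equiv u$.
The other two conditions give Riemann Problems their usual solution.
Indeed, \ref{X3} provides the contact discontinuities and~\ref{X2} makes
weak shocks compressive. If $|l_i\cdot b_i|>1/2$, then by~\eqref{eq:exp}
below no weak $i$--shock satisfies the Lax inequalities.

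By~\ref{X1}, the right hand side of~\eqref{eq:RH} equals
$\Am(u^-,u^+)(u^+-u^-)$, where
\begin{displaymath}
  \Am(u^-,u^+)=\bar A(u^-,u^+)
  +\int_0^1D_{u^+}\Xi\bigl(u^-,u^-+\theta(u^+-u^-)\bigr)\dd\theta
\end{displaymath}
is smooth and $\Am(u,u)=A(u)$. For $v\in\BV(\R;\Omega)$, the product
of~\cite{DLM} is then the measure
\begin{displaymath}
  [A(v)\,Dv]=\Am\bigl(v(x-),v(x+)\bigr)\,Dv\,.
\end{displaymath}
We fix a constant $\hat\lambda$ strictly larger than the moduli of all the
eigenvalues of $\Am$.

\begin{definition}
  \label{def:sol}
  A jump $(u^-,u^+)$ is \emph{admissible} if it satisfies~\eqref{eq:RH}
  with a speed $s$ such that $\lambda_i(u^+)\le s\le\lambda_i(u^-)$ for
  some $i$. A map $u\in\Cs0([0,T];\Lloc(\R;\Omega))$ with
  $\sup_t\tv(u(t))<+\infty$ is an \emph{admissible solution}
  to~\eqref{eq:sys}--\eqref{eq:RH} if, for a.e.~$t$, all jumps of $u(t)$
  are admissible and, for all $\psi\in\Cs1_c(\oi{0,T}\times\R)$,
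  \begin{equation}
    \label{eq:weak}
    \int_0^T\!\!\int_\R u\,\partial_t\psi\dd x\dd t
    =\int_0^T\!\!\int_\R\psi(t,\cdot)\dd\bigl[A(u(t))\,Du(t)\bigr]\dd t\,.
  \end{equation}
\end{definition}

By~\eqref{eq:weak}, an admissible solution is $\Lone$--Lipschitz in time.
Lemma~\ref{lem:curves} below shows that each Riemann Problem with small
data has a unique small \emph{Lax solution}, made of one admissible jump
or centered rarefaction for each family. The next definition
follows~\cite{Bressan95}.

\begin{definition}
  \label{def:SRS}
  A \emph{Riemann semigroup} for~\eqref{eq:sys}--\eqref{eq:RH} is a
  semigroup $S\colon\R_+\times\DD\to\DD$ such that, for some positive
  $\delta$ and $L$,
  \begin{enumerate}
  \item $\DD\subset\BV(\R;\Omega)$ contains all $u$ with
    $\|u\|_{\BV}\le\delta$;
  \item $\|S_tu-S_{t'}v\|_{\Lone}\le L\,(\|u-v\|_{\Lone}+|t-t'|)$ for all
    $u,v\in\DD$ and $t,t'\ge0$;
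  \item if $u\in\DD$ is piecewise constant and $t$ is small, $S_tu$ is
    obtained by juxtaposing the Lax solutions at the jumps of $u$.
  \end{enumerate}
\end{definition}

\begin{theorem}
  \label{thm:iff}
  Let~\ref{A1}--\ref{A3} and~\ref{X1}--\ref{X3} hold. Then,
  \eqref{eq:sys}--\eqref{eq:RH} admits a Riemann semigroup if and only if
  \begin{equation}
    \label{eq:crit}
    b_i=0\quad\mbox{in a neighborhood of the origin, for every genuinely
      nonlinear family } i\,.
  \end{equation}
\end{theorem}

For a smooth family of paths, set
$\gamma_i(\theta)=D_{u^+}\phi(\theta;u,u)\,r_i(u)$. A Taylor expansion
of~\eqref{eq:paths} gives
\begin{displaymath}
  b_i(u)=\int_0^1\bigl(DA(u)\,\gamma_i\bigr)\,\gamma_i'\dd\theta
  -\frac12\,\bigl(DA(u)\,r_i\bigr)\,r_i\,.
\end{displaymath}
Hence~\eqref{eq:crit} holds when $\gamma_i$ stays parallel to $r_i$, as it
does for segments in any smooth system of coordinates.

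To characterize the orbits we use the two local models
of~\cite{Bressan95,CGH}. Given $v\in\BV(\R;\Omega)$ and $\xi\in\R$, let
$U^\sharp_{v,\xi}$ be the Lax solution centered at $(0,\xi)$ with data
$v(\xi-)$, $v(\xi+)$. Let $U^\flat_{v,\xi}$ solve
$\partial_tU+A(v(\xi))\,\partial_xU=0$ with $U(0)=v$.

\begin{theorem}
  \label{thm:uniq}
  Let~\ref{A1}--\ref{A3}, \ref{X1}--\ref{X3} and~\eqref{eq:crit} hold.
  Then, there exist a Riemann semigroup $S$ and a constant $C$ such that,
  for an $\Lone$--Lipschitz map $u\colon[0,T]\to\DD$, the following are
  equivalent:
  \begin{enumerate}
  \item $u(t)=S_tu(0)$ for all $t\in[0,T]$.
  \item $u$ is an admissible solution.
  \item For a.e.~$\tau$ and all $-\infty\le a<\xi<b\le+\infty$, with
    $v=u(\tau)$,
    \begin{enumerate}[label=(\roman*)]
    \item $\displaystyle\lim_{h\to0+}\frac1h
      \int_{\xi-\hat\lambda h}^{\xi+\hat\lambda h}
      \bigl|u(\tau+h,x)-U^\sharp_{v,\xi}(h,x)\bigr|\dd x=0$;
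    \item $\displaystyle\limsup_{h\to0+}\frac1h
      \int_{a+\hat\lambda h}^{b-\hat\lambda h}
      \bigl|u(\tau+h,x)-U^\flat_{v,\xi}(h,x)\bigr|\dd x
      \le C\,\tv(v;\oi{a,b})^2$.
    \end{enumerate}
  \end{enumerate}
  Moreover, $\|S_tu_o\|_{\BV}\le C\,\|u_o\|_{\BV}$ for all $u_o\in\DD$ and
  $t\geq0$.
\end{theorem}

All the well posed theories attached to a given $A$ agree up to third
order. Compare~\cite{AM} for shock curves and~\cite{CG} for conservation
laws.

\begin{corollary}
  \label{cor:two}
  Let $S$ and $S'$ be given by Theorem~\ref{thm:uniq} for the same $A$ and
  for two defects $\Xi$ and $\Xi'$. There is a constant $C$ such that
  $\|S_tu_o-S'_tu_o\|_{\Lone}\le C\,t\,\tv(u_o)^3$ for all $t\ge0$,
  whenever $\|u_o\|_{\BV}$ is small.
\end{corollary}

Finally, \eqref{eq:crit} cannot be dropped from the uniqueness statement.

\begin{theorem}
  \label{thm:non}
  There exist a $3\times3$ matrix $A$ satisfying~\ref{A1}--\ref{A3} and a
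  smooth family of paths whose defect satisfies~\ref{X1}--\ref{X3}, with
  the following property. For every $\delta>0$, a continuum of distinct
  admissible solutions on $[0,2]$, all with
  $\sup_t\|u(t)\|_{\BV}\le\delta$, share the same initial datum.
\end{theorem}

We do not claim that uniqueness fails for \emph{every} defect
violating~\eqref{eq:crit}.

\section{Proofs}

Unless otherwise stated, the constants implied by $\OO(\cdot)$ depend only
on $A$ and $\Xi$. We take $\Omega$ so small that the speeds of different
families range in intervals at positive distance from each other.

\subsection{Preliminary Results}

\begin{lemma}
  \label{lem:curves}
  Let~\ref{A1}--\ref{A3} and~\ref{X1}--\ref{X3} hold. Near the origin, the
  solutions to~\eqref{eq:RH} form $n$ smooth families
  $u^+=K_i(\sigma)(u^-)$, $s=s_i(u^-,\sigma)$. If $\chi_i=0$, then
  $K_i=R_i$ and $s_i=\lambda_i$. If $\chi_i=1$, we can parametrize so that
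  $\lambda_i(K_i(\sigma)(u))=\lambda_i(u)+\sigma$. In this case the jump
  is admissible exactly when $\sigma<0$, and
  \begin{equation}
    \label{eq:exp}
    \begin{aligned}
      K_i(\sigma)(u)&=R_i(\sigma)(u)+\sigma^2\,\nu_i(u)+\OO(|\sigma|^3)\,,\\
      s_i(u,\sigma)&=\lambda_i(u)
      +\bigl(\tfrac12+l_i(u)\cdot b_i(u)\bigr)\,\sigma+\OO(\sigma^2)\,,
    \end{aligned}
  \end{equation}
  where $\nu_i$ is determined by
  \begin{equation}
    \label{eq:nu}
    D\lambda_i\,\nu_i=0\,,\qquad
    l_j\cdot\nu_i=\frac{l_j\cdot b_i}{\lambda_i-\lambda_j}
    \quad\mbox{for }j\ne i\,.
  \end{equation}
\end{lemma}

\begin{proof}
  Relation~\eqref{eq:RH} says that $u^+-u^-$ is an eigenvector of
  $\Am(u^-,u^+)$, say the $i$--th one. Equivalently, it is orthogonal to
  the other $n-1$ left eigenvectors. By the Implicit Function Theorem,
  these equations define a smooth curve through $u^-$ tangent to $r_i$.
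  If $\chi_i=0$, this curve is $R_i$ by~\ref{X3}.

  If $\chi_i=1$, write $s_i=\lambda_i+s'\sigma+\OO(\sigma^2)$ and
  \begin{displaymath}
    u^+-u^-=\sigma\,r_i+\sigma^2\bigl(\tfrac12Dr_i\,r_i+\nu_i\bigr)
    +\OO(|\sigma|^3)\,,\qquad
    \bar A=A+\tfrac\sigma2\,DA\,r_i+\OO(\sigma^2)\,.
  \end{displaymath}
  Differentiating $A\,r_i=\lambda_i\,r_i$ along $r_i$ gives
  $(DA\,r_i)\,r_i+(A-\lambda_i)\,Dr_i\,r_i=r_i$. Hence the terms of order
  $\sigma^2$ in~\eqref{eq:RH} reduce to
  $(A-\lambda_i)\,\nu_i+b_i=(s'-\frac12)\,r_i$. Multiply by the left
  eigenvectors to obtain $s'$ and $l_j\cdot\nu_i$. The parametrization
  gives $D\lambda_i\,\nu_i=0$. The statement on admissibility follows
  from~\eqref{eq:exp} and~\ref{X2}.
\end{proof}

Define the Lax curve $H_i(\sigma)$ as $K_i(\sigma)$ for $\sigma<0$ and as
$R_i(\sigma)$ for $\sigma\ge0$. It is of class $\Cs{1,1}$ in $(u,\sigma)$.
The Inverse Function Theorem then yields the Lax solution to Riemann
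Problems. Its wave sizes, intermediate states and speeds are Lipschitz
functions of the data. Therefore, so is its profile at time $1$ in
$\Lone(\oi{-\hat\lambda,\hat\lambda})$.

Let $S$ be a Riemann semigroup and $w\colon[0,T]\to\DD$ be
$\Lone$--Lipschitz. Estimating the increments of $t\mapsto S_{T-t}w(t)$, one
has the error formula~\cite[Theorem~2.9]{Bressan}
\begin{equation}
  \label{eq:err}
  \|w(T)-S_Tw(0)\|_{\Lone}\le L\int_0^T\liminf_{h\to0+}
  \frac{\|w(t+h)-S_hw(t)\|_{\Lone}}h\dd t\,.
\end{equation}

\begin{lemma}
  \label{lem:err}
  In~\eqref{eq:err}, let $w$ be piecewise constant, with jumps along
  finitely many segments $x=x_\alpha(t)$. Assign to each jump
  $(w^-_\alpha,w^+_\alpha)$ any family $k$ and any small $\sigma$, and set
  \begin{displaymath}
    e_\alpha=\bigl|w_\alpha^+-H_k(\sigma)(w_\alpha^-)\bigr|
    +|\sigma|\,\bigl|\dot x_\alpha-s_k(w_\alpha^-,\sigma)\bigr|
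    +\chi_k\,\max\{\sigma,0\}^2 .
  \end{displaymath}
  Then, $\|w(T)-S_Tw(0)\|_{\Lone}\le\OO(1)\,L\int_0^T\sum_\alpha e_\alpha\dd t$.
\end{lemma}

\begin{proof}
  Near $x_\alpha$, $S_hw(t)$ is a Lax solution. Replace its right datum by
  $H_k(\sigma)(w_\alpha^-)$, and then replace the resulting $k$--wave by a
  single jump with speed $\dot x_\alpha$. On
  $|x-x_\alpha|<\hat\lambda h$, this bounds the $\Lone$ distance from
  $w(t+h)$ by $\OO(1)\,h\,e_\alpha$.
\end{proof}

The next result concerns $\BV$ functions and involves no equation.

\begin{lemma}[{\cite[Theorem~2.6]{Bressan}}]
  \label{lem:BV}
  Let $u$ be $\Lone$--Lipschitz on $[0,T]$, with $\tv(u(t))$ bounded. There
  is a null set $\mathcal N\subset[0,T]$ such that for all
  $\tau\notin\mathcal N$ and $\xi\in\R$ there is a speed $s\in\R$ with the
  following property. Let $U(t,x)$ equal $u(\tau,\xi-)$ for $x<st$ and
  $u(\tau,\xi+)$ for $x>st$. Then, as $h\to0+$,
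  \begin{displaymath}
    u(\tau+ht,\xi+hx)\to U(t,x)\ \mbox{ in }\Lloc(\R^2),\qquad
    u(\tau+h,\xi+hx)\to U(1,x)\ \mbox{ in }\Lloc(\R).
  \end{displaymath}
\end{lemma}

Given $a<b$, we write $J(t)=\oi{a+\hat\lambda t,\,b-\hat\lambda t}$.

\begin{lemma}
  \label{lem:lin}
  Let $\tilde A=A(\tilde u)$ for some $\tilde u\in\Omega$. Let $w$ be
  $\Lone$--Lipschitz in time and solve
  $\partial_tw+\tilde A\,\partial_xw=m_t$, the $m_t$ being uniformly
  bounded measures on $\R$. If $U$ solves the homogeneous equation with
  $U(0)=w(0)$, then
  \begin{displaymath}
    \int_{J(h)}|w(h,x)-U(h,x)|\dd x\le\OO(1)\int_0^h|m_t|\bigl(J(t)\bigr)\dd t\,.
  \end{displaymath}
\end{lemma}

\begin{proof}
  The function $l_i(\tilde u)\cdot(w-U)(h)$ is the integral over
  $t\in[0,h]$ of the measures $l_i(\tilde u)\cdot m_t$ translated by
  $\lambda_i(\tilde u)\,(h-t)$, and $|\lambda_i(\tilde u)|<\hat\lambda$.
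\end{proof}

\subsection{The Case of a Cubic Defect}

In this subsection we assume~\eqref{eq:crit}. By~\eqref{eq:exp}
and~\eqref{eq:nu}, $K_i-R_i$ is $\sigma^3$ times a smooth function, so that
$H_i$ is of class $\Cs{2,1}$.

\subsubsection{Wave Front Tracking}

\begin{proposition}
  \label{prop:wft}
  There exist $\delta_1,K>0$ with the following property. For every
  $\eps>0$ and every piecewise constant $u_o$ with
  $\|u_o\|_{\BV}\le\delta_1$, there is an \emph{$\eps$--approximate
    solution} $u$ with $u(0)=u_o$. This is a piecewise constant function
  on $\R_+\times\R$, $\Lone$--Lipschitz in time, with finitely many
  straight fronts, such that:
  \begin{enumerate}
  \item A \emph{physical} front has a family $k$ and a size $\sigma$, with
    $u^+=H_k(\sigma)(u^-)$ and $|\dot x-s_k(u^-,\sigma)|\le\eps$. If
    $\chi_k=1$, then $\sigma\le\eps$.
  \item The other fronts have speed $\hat\lambda$ and size
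    $\sigma=|u^+-u^-|$. At any time, their sizes add up to at most $\eps$.
  \item $\tv(u(t))\le K\tv(u_o)$, so that
    $\|u(t)\|_{\BV}\le(2K+1)\,\|u_o\|_{\BV}$.
  \item The Glimm potential $Q(u(t))$ is $\OO(\tv(u_o)^2)$ and does not
    increase. At an interaction, the total strength of the physical fronts
    of each family grows by at most $\OO(1)\,|\Delta Q|$.
  \end{enumerate}
\end{proposition}

\begin{proof}
  Apply the algorithm of~\cite{BJ}, \cite[\S\S~7.2--7.3]{Bressan} with the
  curves $H_i$ and the speeds $s_i$. There, the construction and the
  estimates depend on the system only through the Lax solutions and the
  interaction estimates; the conservation form serves only to identify the
  limit.

  The estimates needed are the following. When fronts of sizes $\sigma'$
  and $\sigma''$ meet, the outgoing size in each family differs from the
  sum of the incoming ones by $\OO(|\sigma'\sigma''|)$. With the
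  simplified solver, the non physical front is created with size, or
  changes its size by, $\OO(|\sigma'\sigma''|)$. Each of these errors is
  bounded by the norm of a $\Cs{1,1}$ function of the left state and of
  the two incoming waves, which vanishes when either wave does. Hence
  these estimates hold here, too.
\end{proof}

\subsubsection{The Stability Functional}

We adapt the functional of Bressan, Liu and Yang~\cite{BLY,LiuYang}, which
joins two states by Hugoniot curves. In a conservation law, the jump
relation is symmetric in $u^-$ and $u^+$, while~\eqref{eq:RH} need not be.
We therefore use only admissible shocks, traversed in either direction.
For $q\le0$, set
\begin{displaymath}
  \Gamma_i(q)=K_i(q)\,,\qquad\mu_i(u,q)=s_i(u,q)\,,
\end{displaymath}
and define $\Gamma_i(q)$ and $\mu_i(u,q)$ for $q>0$ by requiring that, for
all $q$,
\begin{equation}
  \label{eq:sym}
  \Gamma_i(-q)=\Gamma_i(q)^{-1},\qquad
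  \mu_i\bigl(\Gamma_i(q)(u),-q\bigr)=\mu_i(u,q)\,.
\end{equation}
If $\chi_i=0$, then $\Gamma_i=R_i$ and $\mu_i=\lambda_i$. In general,
by~\eqref{eq:exp} and~\eqref{eq:crit},
\begin{equation}
  \label{eq:reg}
  \Gamma_i(q)(u)=R_i(q)(u)+q^3\,g_i(u,q)\,,\qquad
  \mu_i(u,q)=\lambda_i(u)+\tfrac12\,\chi_i\,q+q^2\,\tilde g_i(u,q)\,,
\end{equation}
with $g_i$, $\tilde g_i$ smooth up to $q=0$ on either side. Thus
$\Gamma_i$ and $q\,\mu_i$ are of class $\Cs{2,1}$.

For small states $u,v$, define $q_1,\dots,q_n$, the speeds $\Lambda_i$ and
the products $p_i$ by
\begin{displaymath}
  \omega_0=u\,,\quad\omega_i=\Gamma_i(q_i)(\omega_{i-1})\,,\quad\omega_n=v\,,
  \qquad\Lambda_i=\mu_i(\omega_{i-1},q_i)\,,\qquad p_i=q_i\,\Lambda_i\,.
\end{displaymath}
By the Inverse Function Theorem, $q_i$ and $p_i$ are $\Cs{2,1}$ functions
of $(u,v)$, and $\sum_i|q_i|$ is equivalent to $|u-v|$.

Consider now two pairs $(u^-,v^-)$ and $(u^+,v^+)$ which differ in one
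component only. Set $\iota=1$ if the jump is in $v$, and $\iota=-1$ if it
is in $u$. Call $w^\pm$ the two states of this jump.

\begin{lemma}
  \label{lem:key}
  Let $w^+=\Gamma_k(\sigma)(w^-)$ and $s=\mu_k(w^-,\sigma)$. Then, for
  $i=1,\dots,n$,
  \begin{displaymath}
    |q_i^+-q_i^--\delta_{ik}\,\iota\sigma|
    +|p_i^+-p_i^--\delta_{ik}\,\iota\sigma s|
    \le\OO(1)\,|\sigma|\,\Bigl(\sum_{j\ne k}|q_j^-|
    +\chi_k\,|q_k^-|\,|q_k^-+\iota\sigma|\Bigr).
  \end{displaymath}
\end{lemma}

\begin{proof}
  The $2n$ quantities to be estimated form a $\Cs{2,1}$ function $\Psi$ of
  $(u^-,q_1^-,\dots,q_n^-,\sigma)$ which vanishes at $\sigma=0$. Hence,
  setting $q_j^-=0$ for $j\ne k$ changes $\Psi$ by
  $\OO(1)\,|\sigma|\sum_{j\ne k}|q_j^-|$. We may thus assume
  $v^-=\Gamma_k(q)(u^-)$ and, for fixed $u^-$, regard $\Psi$ as a function
  of $(q,\sigma)$. If $\chi_k=0$, all states lie on one integral curve of
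  $r_k$, where $\lambda_k$ is constant, and $\Psi\equiv0$.

  Let $\chi_k=1$. If $q=0$, then $u^-=v^-$ and, by~\eqref{eq:sym},
  $q_i^+=\delta_{ik}\,\iota\sigma$ and $\Lambda_k^+=s$. If
  $q+\iota\sigma=0$, then~\eqref{eq:sym} gives $u^+=v^+$ and
  $\Lambda_k^-=s$. So $\Psi$ vanishes on the three lines $\sigma=0$, $q=0$
  and $q+\iota\sigma=0$. Its second order Taylor polynomial at the origin
  is therefore zero, and $|D\Psi|=\OO(\rho^2)$ on the disc of radius
  $\rho$. At a point with $|(q,\sigma)|=\rho$, integrate from the nearest
  of the three lines. The distances from the other two lines are
  comparable to $\rho$, whence
  $|\Psi|\le\OO(1)\,|\sigma|\,|q|\,|q+\iota\sigma|$.
\end{proof}

\begin{lemma}
  \label{lem:stab}
  If $\delta_1$ is small, there is a constant $L$ such that any two
  $\eps$--approximate solutions $u,v$ satisfy, for all real $a<b$ and all
  $t',t'',h\ge0$,
  \begin{displaymath}
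    \int_{J(h)}|u(t'+h,x)-v(t''+h,x)|\dd x
    \le L\int_a^b|u(t',x)-v(t'',x)|\dd x+\OO(1)\,\eps\,h\,.
  \end{displaymath}
\end{lemma}

\begin{proof}
  Shift time so that $t'=t''=0$. Translating $v$ by an arbitrarily small
  amount, we may assume that fronts of $u$ and of $v$ meet only at finitely
  many times. Let $x_\alpha$, $k_\alpha$, $\sigma_\alpha$ and
  $\iota_\alpha$ refer to the fronts of both solutions, and evaluate $q_i$
  at $(u(t,x),v(t,x))$. Call $B_i(t,x)$ the sum of $|\sigma_\alpha|$ over
  the physical fronts such that
  \begin{displaymath}
    (k_\alpha-i)\,(x-x_\alpha)>0\,,\qquad\mbox{or}\qquad
    k_\alpha=i\ \mbox{ and }\
    \chi_i\,\iota_\alpha\,q_i(t,x)\,(x-x_\alpha)>0\,.
  \end{displaymath}
  Define
  \begin{displaymath}
    W_i=1+\kappa_1\,B_i+\kappa_2\,\bigl(Q(u)+Q(v)\bigr)\,,\qquad
    \Phi(t)=\sum_{i=1}^n\int_{J(t)}|q_i|\,W_i\dd x\,.
  \end{displaymath}
  The constant $\kappa_1$ is chosen below. By~4.~in
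  Proposition~\ref{prop:wft}, we can then take $\kappa_2$ so large that
  $\Phi$ does not increase at interactions. Finally, $\delta_1$ is reduced
  so that
  \begin{equation}
    \label{eq:small}
    1\le W_i\le2\,,\qquad\kappa_1\,|\sigma_\alpha|\le1\,,\qquad
    \kappa_1\,|q_i|\le1\,.
  \end{equation}
  Thanks to~\eqref{eq:small}, the constants below do not depend on
  $\kappa_1$ or $\kappa_2$.

  At a front $\alpha$, set $\varphi_i^\pm=q_i^\pm(\Lambda_i^\pm-\dot x_\alpha)$.
  The quantity $|q_i|\,W_i\,\Lambda_i$ is constant between fronts and
  $|\Lambda_i|<\hat\lambda$. Hence, for all but finitely many times,
  \begin{displaymath}
    \dot\Phi\le\sum_{x_\alpha\in J(t)}\sum_{i=1}^nE_{\alpha,i}\,,\qquad
    E_{\alpha,i}=W_i^+\sgn(q_i^+)\,\varphi_i^+-W_i^-\sgn(q_i^-)\,\varphi_i^-\,.
  \end{displaymath}
  At a non physical front, $q_i$ and $\varphi_i$ jump by
  $\OO(\sigma_\alpha)$. Either $q_i^+q_i^->0$ and $W_i^+=W_i^-$, or
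  $q_i^\pm=\OO(\sigma_\alpha)$. Thus these fronts contribute $\OO(\eps)$
  altogether.

  Fix a physical front, drop the index $\alpha$ and write
  \begin{displaymath}
    q=q_k^-\,,\qquad\tilde q=q+\iota\sigma\,,\qquad
    P=\sum_{j\ne k}|q_j^-|\,,\qquad\EE=\eps+P+\chi_k\,|q\,\tilde q|\,.
  \end{displaymath}
  We have $w^+=\Gamma_k(\sigma)(w^-)+\OO(\eps|\sigma|)$ and
  $\dot x=\mu_k(w^-,\sigma)+\OO(\eps)$. Since
  $\varphi_i^\pm=p_i^\pm-\dot x\,q_i^\pm$, Lemma~\ref{lem:key} gives
  \begin{equation}
    \label{eq:K}
    |q_i^+-q_i^--\delta_{ik}\,\iota\sigma|+|\varphi_i^+-\varphi_i^-|
    =\OO(|\sigma|\,\EE)\,.
  \end{equation}
  Moreover, $\Lambda_k^-=\mu_k(u^-,q)+\OO(P)=\mu_k(v^-,-q)+\OO(P)$
  by~\eqref{eq:sym}. Use the first expression if $\iota=-1$ and the second
  one if $\iota=1$. By~\eqref{eq:reg} and the Mean Value Theorem,
  \begin{equation}
    \label{eq:flux}
    \varphi_k^-=-\iota\,\chi_k\,m\,q\,\tilde q+\OO\bigl(|q|\,(\eps+P)\bigr)
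    \qquad\mbox{for some }m\in[\tfrac14,1]\,.
  \end{equation}
  We claim that, for a constant $c>0$,
  \begin{align}
    \label{eq:Ei}
    E_i&\le-c\,\kappa_1\,|\sigma|\,|q_i^-|+\OO(|\sigma|\,\EE)
         \qquad\mbox{for }i\ne k\,,\\
    \label{eq:Ek}
    E_k&\le-c\,\kappa_1\,|\sigma|\,\chi_k\,|q\,\tilde q|+\OO(|\sigma|\,\EE)\,.
  \end{align}

  \emph{The case $i\ne k$.} If $q_i^+q_i^->0$, then
  $W_i^+-W_i^-=\kappa_1|\sigma|\sgn(k-i)$, while $\Lambda_i^--\dot x$ has
  the sign of $i-k$ and is bounded away from zero. So~\eqref{eq:Ei} follows
  from~\eqref{eq:K}. If $q_i^+q_i^-\le0$, then $q_i^\pm=\OO(|\sigma|\,\EE)$
  by~\eqref{eq:K}, and~\eqref{eq:Ei} follows from~\eqref{eq:small}.

  \emph{The case $i=k$ and $q\,q_k^+>0$.} Now
  $W_k^+-W_k^-=\iota\,\chi_k\,\kappa_1|\sigma|\sgn q$.
  By~\eqref{eq:small}--\eqref{eq:flux},
  \begin{displaymath}
    E_k=\iota\,\chi_k\,\kappa_1|\sigma|\,\varphi_k^-+\OO(|\sigma|\,\EE)
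    =-\chi_k\,\kappa_1|\sigma|\,m\,q\,\tilde q+\OO(|\sigma|\,\EE)\,.
  \end{displaymath}
  This gives~\eqref{eq:Ek} if $q\,\tilde q\ge0$. Otherwise
  $|\tilde q|\le|\tilde q-q_k^+|=\OO(|\sigma|\,\EE)$, and~\eqref{eq:Ek}
  holds again.

  \emph{The case $i=k$ and $q\,q_k^+\le0$.} Here
  $|q|\le|q_k^+-q|=\OO(|\sigma|)$, so that
  \begin{displaymath}
    \varphi_k^\pm=-\iota\,\chi_k\,m\,q\,\tilde q+\OO(|\sigma|\,\EE)\,.
  \end{displaymath}
  Hence~\eqref{eq:Ek} holds whenever
  $\chi_k|q\,\tilde q|=\OO(|\sigma|\,\EE)$. This is so if $\chi_k=0$, if
  $q=0$, if the front is a rarefaction (because $0<\sigma\le\eps$), or if
  $\tilde q\,q_k^+\le0$ (because of~\eqref{eq:K}). In the remaining
  situation $\chi_k=1$, $\sigma<0$, and both $\tilde q$ and $q_k^+$ have
  the sign opposite to that of $q$. Then
  $\sgn q=\sgn(q-\tilde q)=\iota$, and
  \begin{displaymath}
    E_k=-\iota\,(W_k^+\varphi_k^++W_k^-\varphi_k^-)
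    =(W_k^++W_k^-)\,m\,q\,\tilde q+\OO(|\sigma|\,\EE)
    \le-\tfrac12\,|q\,\tilde q|+\OO(|\sigma|\,\EE)\,.
  \end{displaymath}
  As $\kappa_1|\sigma|\le1$, the claim is proved.

  Adding~\eqref{eq:Ei} and~\eqref{eq:Ek}, we get
  $\sum_iE_i\le-c\,\kappa_1|\sigma|\,(\EE-\eps)+C_1|\sigma|\,\EE$ for a
  constant $C_1$. With $\kappa_1=C_1/c$, this is $C_1\,\eps\,|\sigma|$.
  Therefore $\dot\Phi\le\OO(\eps)$. Since $\Phi$ is equivalent to the
  $\Lone$ distance on $J(t)$, the lemma follows.
\end{proof}

\subsubsection{Proof of Theorem~\ref{thm:uniq}}

This also proves that~\eqref{eq:crit} is sufficient in
Theorem~\ref{thm:iff}.

\paragraph{Construction of $S$.} Let
$\DD_1=\{u\colon\|u\|_{\BV}\le\delta_1\}$ and $u_o\in\DD_1$. Sampling
$u_o$, we get piecewise constant data converging to $u_o$ in $\Lloc$,
with no larger supremum or total variation. Take corresponding
$\eps$--approximate solutions, with $\eps\to0$. By Lemma~\ref{lem:stab},
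they converge in $\Lloc$ at every time $t$ to a limit $S_tu_o$,
independent of all choices. In the limit, $t\mapsto S_tu_o$ is uniformly
$\Lone$--Lipschitz, $\|S_tu_o\|_{\BV}\le(2K+1)\|u_o\|_{\BV}$ and
\begin{equation}
  \label{eq:loc}
  \int_{J(h)}|S_hu_o-S_hv_o|\dd x\le L\int_a^b|u_o-v_o|\dd x
  \qquad\mbox{for all }u_o,v_o\in\DD_1\,.
\end{equation}
Lemma~\ref{lem:stab} with $t'=t$ and $t''=0$ gives
$S_{t+h}u_o=S_hS_tu_o$ whenever $S_tu_o\in\DD_1$. If $u_o\in\DD_1$ is
piecewise constant, no interaction occurs before a time independent of
$\eps$, and until then the approximations converge to the juxtaposed Lax
solutions. Hence $S$ is a Riemann semigroup on
\begin{displaymath}
  \DD=\{u\in\DD_1\colon S_tu\in\DD_1\mbox{ for all }t\ge0\}\,,
  \qquad\mbox{with }\delta=\delta_1/(2K+1)\,.
\end{displaymath}

\paragraph{1.~implies~3.} We prove~(i) and~(ii) for $h\mapsto S_hv$, for
every $v\in\DD$. Estimate~\eqref{eq:loc}, applied on
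$\oi{\xi-2\hat\lambda h,\xi+2\hat\lambda h}$ to $v$ and to the Riemann
datum $U^\sharp_{v,\xi}(0)\in\DD_1$, gives~(i).

Set $V=\tv(v;\oi{a,b})$ and $\tilde A=A(v(\xi))$. Sample $v$ inside
$\oi{a,b}$ only, and let $w$ be an $\eps$--approximate solution with this
datum. Then $\tv(w(t))\le KV$ and $|w-v(\xi)|\le(K+1)V$. At a physical
front, $\Delta w=\sigma\,r_k(v(\xi))+\OO(V|\sigma|)$ and
$\dot x=\lambda_k(v(\xi))+\OO(V+\eps)$. Hence the measure
\begin{displaymath}
  \partial_tw+\tilde A\,\partial_xw
  =\sum_\alpha(\tilde A-\dot x_\alpha)\,\Delta w(t,x_\alpha)\,\delta_{x_\alpha}
\end{displaymath}
has mass $\OO(V^2+\eps)$ at each time. Apply Lemma~\ref{lem:lin}, refine
the sampling and let $\eps\to0$. By Lemma~\ref{lem:stab}, $w(h)\to S_hv$
in $\Lloc(J(h))$, and we obtain~(ii).

\paragraph{3.~implies~1.} Let~(i) and~(ii) hold at $\tau$ and fix
$\eta>0$. Choose points $x_1<\dots<x_N$ such that $v=u(\tau)$ has total
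variation $V_j<\eta$ on each of the open intervals $I_0,\dots,I_N$ into
which they divide $\R$, and pick $\xi_j\in I_j$. Both $u(\tau+h)$ and
$S_hv$ satisfy~(i) at each $x_j$ and~(ii) on each $I_j$. Therefore
\begin{displaymath}
  \limsup_{h\to0+}\frac1h\,\|u(\tau+h)-S_hv\|_{\Lone}
  \le2C\sum_jV_j^2\le2C\,\eta\,\tv(v)\,.
\end{displaymath}
Let $\eta\to0$ and use~\eqref{eq:err}.

\paragraph{3.~implies~2.} Let~(i) and~(ii) hold at a time
$\tau\notin\mathcal N$, with $\mathcal N$ as in Lemma~\ref{lem:BV}.
Comparing that lemma with~(i), we see that at each jump of $v=u(\tau)$ the
Lax solution consists of a single jump. This jump is thus admissible, and
its speed satisfies $s\,\Delta v=\Am\,\Delta v$.

Take $\psi\in\Cs1_c(\R)$ and $\eta$, $x_j$, $I_j$, $\xi_j$ as above. Let
$I_j(h)$ be $I_j$ shortened by $\hat\lambda h$ at each end. As $h\to0+$,
\begin{align*}
  \frac1h\int_{x_j-\hat\lambda h}^{x_j+\hat\lambda h}
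  \bigl(U^\sharp_{v,x_j}(h)-v\bigr)\,\psi\dd x
  &\to-\psi(x_j)\,[A(v)\,Dv](\{x_j\})\,,\\
  \frac1h\int_{I_j(h)}\bigl(U^\flat_{v,\xi_j}(h)-v\bigr)\,\psi\dd x
  &\to-\int_{I_j}\psi\,A(v(\xi_j))\dd Dv\,.
\end{align*}
The second limit follows from the explicit form of $U^\flat$, Fubini's
Theorem and dominated convergence. On $I_j$ we have
$\Am(v(x-),v(x+))=A(v(\xi_j))+\OO(\eta)$. By~(i) and~(ii), replacing the
local models by $u(\tau+h)$ costs at most $C\,\eta\,\tv(v)\sup|\psi|$ in
the limit. Letting $\eta\to0$, we find that the Lipschitz function
$t\mapsto\int u(t)\,\psi\dd x$ has right derivative
$-\int\psi\dd[A(v)\,Dv]$ at $\tau$. This holds for a.e.~$\tau$,
and~\eqref{eq:weak} follows.

\paragraph{2.~implies~3.} The function $u$ is locally $\BV$ in $(t,x)$,
and~\eqref{eq:weak} reads $D_tu=-\Am(u(t,x-),u(t,x+))\,D_xu$. On the
approximate jump set, $Du$ is the jump of $u$ times the unit normal
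$(n_t,n_x)$ times $\mathcal H^1$, see~\cite[\S\S~3.7--3.9]{AFP}. Hence
$(n_t+n_x\,\Am)$ annihilates the jump outside an $\mathcal H^1$--null set.
Add to $\mathcal N$ the projection of this set on the time axis. For
$\tau\notin\mathcal N$, each jump of $v=u(\tau)$ is an approximate jump of
$u$ with normal parallel to $(-s,1)$, where $s$ is the speed in
Lemma~\ref{lem:BV}. So $s$ satisfies~\eqref{eq:RH}. For a.e.~such $\tau$
all jumps are admissible, and the limit in Lemma~\ref{lem:BV} is the Lax
solution. This proves~(i).

For~(ii) we use Lebesgue points of the total variation, an idea due
to~\cite{BDL,BG}. The maps $t\mapsto\tv(u(t);I)$ are bounded and lower
semicontinuous. Let $\tau$ satisfy~(i) and be a Lebesgue point of all of
them, as $I$ ranges over the open intervals with rational or infinite
endpoints. Set $V=\tv(v;\oi{a,b})$ and $V(h)=\tv(u(\tau+h);J(h))$. Given
$\eta>0$, choose such an interval $I$, containing the closure of
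$\oi{a,b}$, with
\begin{displaymath}
  \tv(v;I)\le V+|\Delta v(a)|+|\Delta v(b)|+\eta\,,
\end{displaymath}
where terms at infinite endpoints are omitted. By~(i) and lower
semicontinuity, the total variation of $u(\tau+h)$ on
$\oi{a-\hat\lambda h,a+\hat\lambda h}$ is at least $|\Delta v(a)|-o(1)$,
and likewise at $b$. Hence
\begin{displaymath}
  V(h)\le V+\eta+\bigl|\tv(u(\tau+h);I)-\tv(v;I)\bigr|+o(1)\,.
\end{displaymath}
Since $\eta$ is arbitrary,
\begin{equation}
  \label{eq:mean}
  \lim_{h\to0+}\frac1h\int_0^h\max\{V(t)-V,0\}\dd t=0\,.
\end{equation}
Comparing the averages of $u(\tau+t)$ and of $v$ on a fixed compact
subinterval of $\oi{a,b}$, we get $|u(\tau+t)-v(\xi)|\le V(t)+V+o(1)$ on
$J(t)$. With $\tilde A=A(v(\xi))$, we have
$\partial_tu+\tilde A\,\partial_xu=(\tilde A-\Am)\,D_xu$. By
Lemma~\ref{lem:lin},
\begin{displaymath}
  \frac1h\int_{J(h)}\bigl|u(\tau+h)-U^\flat_{v,\xi}(h)\bigr|\dd x
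  \le\frac{\OO(1)}h\int_0^hV(t)\,\bigl(V(t)+V+o(1)\bigr)\dd t\,.
\end{displaymath}
As $V(t)$ is bounded, (ii) follows from~\eqref{eq:mean}. \qed

\begin{proof}[Proof of Corollary~\ref{cor:two}]
  Apply Lemma~\ref{lem:err} to $S$ and to an $\eps$--approximate solution
  built with $\Xi'$. By~\eqref{eq:exp} and~\eqref{eq:crit}, a physical
  front has $e_\alpha=\OO(|\sigma_\alpha|^3+\eps|\sigma_\alpha|)$. The
  other fronts contribute $\OO(\eps)$. Then pass to the limit defining
  $S'_tu_o$.
\end{proof}

\subsection{The Case of a Quadratic Defect}

\subsubsection{Loss of Lipschitz Dependence}

We complete the proof of Theorem~\ref{thm:iff}. Let $S$ be a Riemann
semigroup with constants $\delta$ and $L$. Fix a genuinely nonlinear
family $i$ and a small state $\bar u$ with $|\bar u|<\delta$. Evaluate
$\lambda_j$, $l_j$, $r_j$, $b_i$ and $\nu_i$ at $\bar u$, and set
\begin{displaymath}
  \beta_j=l_j\cdot b_i\,,\qquad\vartheta=\tfrac12+\beta_i\in\oi{0,1}\,,
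  \qquad\Theta=\max\{\vartheta,1-\vartheta\}\,.
\end{displaymath}
We show that all $\beta_j$ vanish, by testing $S$ on a cascade of weak
$i$--shocks.

\paragraph{A scalar cascade.} Consider decreasing step functions
$w(\tau,\cdot)$ whose jumps travel with speed
$(1-\vartheta)\,w^-+\vartheta\,w^+$ and merge upon meeting. We describe
the construction for $\Theta=1-\vartheta$. The other case is obtained
through $w(\tau,y)\mapsto-w(\tau,-y)$.

Fix $N$ and take $N+1$ jumps, numbered $0,\dots,N$ from left to right, of
heights $a_0=1$ and $a_m=2^{m-1}$ for $m\ge1$. Place them so that the
leftmost jump absorbs the $m$--th one at time $\tau_m=m$. To do so, draw
the broken line followed by the leftmost jump and trace the others
backward from its corners; the speeds decrease from left to right, so no
other intersection occurs. At the $m$--th merging both jumps have height
$a_m$. Their relative speed is $a_m$, and the merged jump is faster than
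the right one by $\Theta\,a_m$.

Let $\tilde w$ be obtained by moving the initial position of jump $0$ to
the left by $\eta=1/2$. A displacement $\xi$ of the leftmost jump delays
the $m$--th merging by $\xi/a_m$ and displaces the merged jump by
$\Theta\,\xi$. These delays are less than $1$, so the pattern is
unchanged. With $T=N+1$, the merging times $\tilde\tau_m$ of $\tilde w$
and the distances satisfy
\begin{equation}
  \label{eq:casc}
  \tilde\tau_m-\tau_m=\frac{\Theta^{m-1}\eta}{a_m}\,,\qquad
  \|(w-\tilde w)(0)\|_{\Lone}=\eta\,,\qquad
  \|(w-\tilde w)(T)\|_{\Lone}=(2\Theta)^N\eta\,.
\end{equation}

\paragraph{Approximate solutions to the system.} In the rest of this
proof, the constants in $\OO(\eps^p)$ may depend on $N$ and $L$. Use the
variables $\tau=\eps t$ and $y=x-\lambda_it$, and let $(t_m,x_m)$ be the
merging points of $w$. Call $g(\tau,y)$ the sum of the squared heights of
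the jumps of $w(\tau)$ to the left of $y$. Define
\begin{align*}
  z_j(t,x)&=g(\tau,y)-\sum_{m\colon t_m\le t}2\,a_m^2\;
            \mathbf 1_{\{x>x_m+\lambda_j(t-t_m)\}}\qquad(j\ne i)\,,\\
  u^\eps(t,x)&=R_i\bigl(\eps\,w(\tau,y)\bigr)(\bar u)
               +\eps^2\sum_{j\ne i}\frac{\beta_j}{\lambda_i-\lambda_j}\;
               z_j(t,x)\;r_j\,.
\end{align*}
At time $t_m$, $g$ increases by $2a_m^2$ on $x>x_m$. Hence $u^\eps$ is
$\Lone$--Lipschitz in time. For small $\eps$ it takes values in $\DD$.

At a jump of $w$, let $d=w^+-w^-<0$ and
$\sigma=\eps d-\eps^2d^2\,l_i\cdot\nu_i$. Each $z_j$ jumps by $d^2$ there,
and $u^-=R_i(\eps w^-)(\bar u)+\OO(\eps^2)$. So~\eqref{eq:exp}
and~\eqref{eq:nu} give
\begin{displaymath}
  u^+=K_i(\sigma)(u^-)+\OO(\eps^3)\,,\qquad
  s_i(u^-,\sigma)=\lambda_i+\eps\,(w^-+\vartheta\,d)+\OO(\eps^2)
  =\dot x+\OO(\eps^2)\,.
\end{displaymath}
At any other jump, $u^+-u^-=\sigma\,r_j$ with $\sigma=\OO(\eps^2)$, and
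$\dot x=\lambda_j=s_j(u^-,\sigma)+\OO(\eps)$. In both cases
$e_\alpha=\OO(\eps^3)$ in Lemma~\ref{lem:err}, so that
\begin{displaymath}
  \|u^\eps(T/\eps)-S_{T/\eps}u^\eps(0)\|_{\Lone}=\OO(\eps^2)\,.
\end{displaymath}
The same holds for the function $\tilde u^\eps$ built from $\tilde w$.
Therefore
\begin{equation}
  \label{eq:test}
  \|(u^\eps-\tilde u^\eps)(T/\eps)\|_{\Lone}
  \le L\,\|(u^\eps-\tilde u^\eps)(0)\|_{\Lone}+\OO(\eps^2)
  =L\,|r_i|\,\eps\,\eta+\OO(\eps^2)\,.
\end{equation}

\paragraph{Conclusion.} At time $T/\eps$, the differences $w-\tilde w$ and
$g-\tilde g$ are supported in an interval whose length does not depend on
$\eps$. The $m$--th $j$--fronts of $u^\eps$ and $\tilde u^\eps$ lie at
distance $|\lambda_i-\lambda_j|\,(\tilde\tau_m-\tau_m)/\eps$, up to a
bounded error. By~\eqref{eq:casc},
\begin{align*}
  \|l_i\cdot(u^\eps-\tilde u^\eps)(T/\eps)\|_{\Lone}
  &=\eps\,\eta\,(2\Theta)^N+\OO(\eps^2)\,,\\
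  \|l_j\cdot(u^\eps-\tilde u^\eps)(T/\eps)\|_{\Lone}
  &=2\,\eps\,\eta\,|\beta_j|\sum_{m=1}^N(2\Theta)^{m-1}+\OO(\eps^2)
    \qquad(j\ne i)\,.
\end{align*}
Insert this in~\eqref{eq:test}, divide by $\eps\,\eta$ and let $\eps\to0$.
Since $2\Theta=1+2|\beta_i|\ge1$, we obtain
\begin{displaymath}
  \bigl(1+2|\beta_i|\bigr)^N+2N\sum_{j\ne i}|\beta_j|
  \le L\,|r_i|\sum_{j=1}^n|l_j|\,.
\end{displaymath}
The right hand side does not depend on $N$, hence $b_i(\bar u)=0$. \qed

\subsubsection{Loss of Uniqueness}

We prove Theorem~\ref{thm:non}. The solutions contain pairs of shocks that
merge at times close to $2^{-k}$. Each merging emits a small shock, which
hits the next pair to merge and so alters its merging time. Time shifts
are multiplied by about $-4$ at each step. Since this chain has no first
step, the last merging time is not determined by the initial datum.

\paragraph{The system.} Let $\kappa=16$. Write $d=u^+-u^-$,
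$\bar u=\frac12(u^++u^-)$ and set
\begin{displaymath}
  A(u)=\begin{bmatrix}u_1-1&u_3&0\\u_3&u_2+1&0\\0&0&0\end{bmatrix},\qquad
  \Xi=\kappa\,(2+\bar u_2-\bar u_1)
  \begin{bmatrix}
    d_2\,(d_2-\kappa d_1^2)/(1-\kappa^3d_2^3)\\
    -d_1\,(d_1-\kappa d_2^2)/(1-\kappa^3d_1^3)\\0
  \end{bmatrix}.
\end{displaymath}
Near the origin, the first and third fields are genuinely nonlinear, with
$l_i(0)\cdot b_i(0)=0$. The second field has $\lambda_2=0$ and
$r_2=(0,0,1)$, and $\Xi$ vanishes along it. So~\ref{A1}--\ref{A3}
and~\ref{X1}--\ref{X3} hold.

This defect comes from a smooth family of paths. Follow the segment from
$u^-$ to $u^+$, and then two rectangular loops based at $u^+$. The first
has signed sides $d_2$ and $\Xi_1/d_2$, along the $u_2$ and $u_3$ axes.
Suitably oriented, it adds $(\oint u_3\dd u_2,0,0)=(\Xi_1,0,0)$
to~\eqref{eq:paths}. The second has signed sides $d_1$ and $\Xi_2/d_1$,
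along the $u_1$ and $u_3$ axes, and adds $(0,\Xi_2,0)$. The four sides are
smooth functions of $(u^-,u^+)$ and vanish for $u^-=u^+$.

Our solutions have $u_3\equiv0$. A substitution in~\eqref{eq:RH} shows
that in this plane the following jumps, of \emph{strength} $\sigma>0$, are
admissible:
\begin{equation}
  \label{eq:LR}
  \begin{array}{l@{\qquad}l@{\qquad}l}
    \mbox{left going:}&d=(-\sigma,\kappa\sigma^2,0)\,,&s=\bar u_1-1\,;\\
    \mbox{right going:}&d=(\kappa\sigma^2,-\sigma,0)\,,&s=\bar u_2+1\,.
  \end{array}
\end{equation}
The vectors $d$ do not depend on the state. Hence shocks with opposite
directions cross with no change in strength. Two shocks with the same
direction and strengths $\sigma,\sigma'$ have the same total jump as one
shock of strength $F$ in that direction together with one of strength $E$
in the opposite direction, provided
\begin{displaymath}
  F=\sigma+\sigma'+\kappa E^2\,,\qquad E=\kappa\,(F^2-\sigma^2-\sigma'^2)\,.
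\end{displaymath}
The Implicit Function Theorem gives smooth $E(\sigma,\sigma')$ and
$F(\sigma,\sigma')$. Since $E=0$ when $\sigma\sigma'=0$,
\begin{equation}
  \label{eq:EF}
  E=\sigma\sigma'\,\bigl(2\kappa+\OO(\sigma+\sigma')\bigr)>0\,,\qquad
  F=\sigma+\sigma'+\OO(\sigma^2\sigma'^2)\,.
\end{equation}

\paragraph{The pattern.} Fix a small $\eps>0$; below, all implied
constants are absolute. Set $t_k=2^{-k}$ and $\eps_k=\eps\,t_k$.
By~\eqref{eq:EF}, the map $\rho\mapsto E(F(\rho,\eps_k),\eps_k)$ sends
$[0,\kappa\eps_k^2]$ into $[0,\kappa\eps_{k-1}^2]$. Iterating it downward
from larger and larger indices, a diagonal argument gives numbers
$\rho_k$, for $k\ge-1$, such that
\begin{equation}
  \label{eq:rho}
  \rho_{k-1}=E(\eps_k',\eps_k)\,,\qquad\mbox{where}\qquad
  \eps_k'=F(\rho_k,\eps_k)\,.
\end{equation}
Consequently $\rho_k=8\,\eps_k^2+\OO(\eps_k^3)$ and
$\eps_k'=\eps_k+8\,\eps_k^2+\OO(\eps_k^3)$. For $k\ge0$, we seek merging
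times of the form
\begin{displaymath}
  \tau_k=t_k\,(1-z_k)\,,\quad z_k\in[\tfrac18,\tfrac38]\,;\qquad\qquad
  T_k=t_k\,(1-\eps_k\,y_k)\,,\quad y_k\in[\tfrac34,\tfrac54]\,.
\end{displaymath}
The number $y_0\in[\frac34,\frac54]$ is chosen arbitrarily, while the
other $y_k$ and all the $z_k$ are unknowns. The fronts are
\begin{displaymath}
  \begin{array}{c|c|c|l}
    \mbox{front}&\mbox{lifetime}&\mbox{strength}&\mbox{starting point}\\ \hline
    X_k&[0,\tau_k[&\eps_k&\mbox{see~\eqref{eq:init}}\\
    Y_k&[0,T_k[&\eps_k&\mbox{see~\eqref{eq:init}}\\
    M_k&[T_{k+1},\tau_k[&\rho_k&\mbox{end of }Y_{k+1}\\
    X_k'&[\tau_k,T_k[&\eps_k'&\mbox{end of }X_k\\
    Z_k&[T_k,2]&F(\eps_k',\eps_k)&\mbox{end of }Y_k\\ \hline
    N_k&[\tau_k,2]&E(\rho_k,\eps_k)&\mbox{end of }X_k
  \end{array}
\end{displaymath}
The first five form \emph{stage} $k$. They go left if $k$ is even and
right if $k$ is odd, while $N_k$ goes in the direction opposite to stage
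$k$. Stage $-1$ consists of $M_{-1}$ alone, with lifetime $[T_0,2]$. The
intended interactions are
\begin{equation}
  \label{eq:inter}
  M_k+X_k\to X_k'+N_k\quad\mbox{at time }\tau_k\,,\qquad
  X_k'+Y_k\to Z_k+M_{k-1}\quad\mbox{at time }T_k\,.
\end{equation}
By~\eqref{eq:rho}, both preserve the total jump.

Describe a front $\alpha$ by $c_\alpha=t+x_\alpha$ if it goes left, and by
$c_\alpha=t-x_\alpha$ if it goes right. Two opposite fronts have crossed
when $c_\alpha+c_\beta<2t$. The initial positions are
\begin{equation}
  \label{eq:init}
  c_{X_k}(0)=t_k\,(\tfrac23+\tfrac25\,\eps_k)\,,\qquad
  c_{Y_k}(0)=t_k\,(\tfrac23+\tfrac75\,\eps_k)\,.
\end{equation}
Order the fronts with a given direction by
\begin{displaymath}
  \cdots\prec N_{k+1}\prec M_k\prec X_k\prec X_k'\prec Y_k\prec Z_k
  \prec N_{k-1}\prec M_{k-2}\prec\cdots
\end{displaymath}
Let $B_\ell=\sum_{k\ \mathrm{even}}2\eps_k$ and
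$B_r=\sum_{k\ \mathrm{odd}}2\eps_k$, the sums being over $k\ge0$. Set
$B_\alpha=B_\ell$ or $B_r$, according to whether $\alpha$ goes left or
right. We impose
\begin{equation}
  \label{eq:ode}
  \dot c_\alpha=-B_\alpha+\frac{\sigma_\alpha}2
  +\sum_{\beta\succ\alpha}\sigma_\beta
  -\kappa\sum_{\beta\ \mathrm{opposite\ to}\ \alpha}
  \sigma_\beta^2\;\mathbf 1_{\{c_\alpha+c_\beta<2t\}}\,,
\end{equation}
where the sums run over the fronts alive at time $t$. The incoming fronts
in~\eqref{eq:inter} do meet if, for all $k\ge0$, the two gaps
\begin{displaymath}
  \mathcal F_k=c_{Y_k}(T_k)-c_{X_k'}(T_k)\,,\qquad
  \mathcal G_k=c_{X_k}(\tau_k)-c_{M_k}(\tau_k)
\end{displaymath}
vanish.

\paragraph{A fixed point.} The sum of all strengths is $\OO(\eps)$, so the
right hand side of~\eqref{eq:ode} is bounded by $C_0\,\eps$ for an
absolute $C_0$. Let $\mathcal K$ be the set of the families
$\bigl((c_\alpha),(z_k)_{k\ge0},(y_k)_{k\ge1}\bigr)$ with $z_k$, $y_k$ in
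the above intervals and $c_\alpha\colon[0,2]\to[-3,3]$ Lipschitz with
constant $C_0\,\eps$. It is convex and, in the product topology, compact.

Define a map of $\mathcal K$ into itself as follows. The new $c_\alpha$
is constant outside the lifetime of $\alpha$, and inside it is the
primitive of the right hand side of~\eqref{eq:ode}. Its starting value is
given by~\eqref{eq:init} for $X_k$ and $Y_k$, and by the end points of
these new curves for the other fronts. The new $z_k$ and $y_{k+1}$ are the
projections of $z_k+\mathcal F_k$ and $y_{k+1}-\mathcal G_k$ on the
respective intervals. The function $2t-c_\alpha-c_\beta$ has slope at
least $1$, so it vanishes at most once. By dominated convergence the map
is continuous, and the Schauder--Tychonoff Theorem provides a fixed point.

We now estimate this fixed point. The Lipschitz bound and the starting
values give
\begin{equation}
  \label{eq:rough}
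  \begin{aligned}
    c_\alpha(t)&=\tfrac23\,t_k+\OO\bigl(\eps\,(t_k+t)\bigr)
    &&\mbox{for }\alpha\mbox{ in stage }k\,,\\
    c_{N_k}(t)&=(\tfrac43-2z_k)\,t_k+\OO\bigl(\eps\,(t_k+t)\bigr)\,,
    &&\tfrac43-2z_k\in[\tfrac7{12},\tfrac{13}{12}]\,.
  \end{aligned}
\end{equation}
Let $\alpha$ be in stage $k$ and $t<T_k$. By~\eqref{eq:rough}, $\alpha$
has crossed only fronts with index at least $k-1$, so the last sum
in~\eqref{eq:ode} is $\OO(\eps_k^2)$. The fronts $\beta\succ\alpha$ alive
outside stage $k$ are the $X_j$ and $Y_j$ with $j=k-2,k-4,\dots$, and
their total strength is $B_\alpha-\frac83\eps_k$. Thus, up to errors
$\OO(\eps_k^2)$,
\begin{equation}
  \label{eq:vel}
  \dot c_{M_k}=-\tfrac23\,\eps_k\,,\qquad
  \dot c_{X_k}=\dot c_{X'_k}=-\tfrac76\,\eps_k\,,\qquad
  \dot c_{Y_k}=-\tfrac{13}6\,\eps_k\,.
\end{equation}
Since $c_{M_k}(T_{k+1})=2\,T_{k+1}-c_{Y_{k+1}}(T_{k+1})$, we deduce
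\begin{align*}
  c_{X_k}(\tau_k)&=\tfrac23\,t_k
                   +\eps_kt_k\,\bigl(\tfrac25-\tfrac76(1-z_k)+\OO(\eps)\bigr)\,,\\
  c_{M_k}(\tau_k)&=\tfrac23\,t_k
                   +\eps_kt_k\,\bigl(\tfrac{23}{120}-\tfrac12\,y_{k+1}
                   -\tfrac23(\tfrac12-z_k)+\OO(\eps)\bigr)\,,
\end{align*}
whence
\begin{equation}
  \label{eq:G}
  \mathcal G_k=\tfrac12\,\eps_kt_k\,
  \bigl(z_k+y_{k+1}-\tfrac54+\OO(\eps)\bigr)\,.
\end{equation}

For $\mathcal F_k$ we need a cancellation. Let $\alpha$ and $\alpha'$ have
the same direction, with $|c_\alpha-c_{\alpha'}|\le\gamma$ on a time
interval $I$. For a given $\beta$, their indicator functions
in~\eqref{eq:ode} can differ only where $|2t-c_\alpha-c_\beta|\le\gamma$.
Hence
\begin{equation}
  \label{eq:cross}
  \int_I\bigl|\mathbf 1_{\{c_\alpha+c_\beta<2t\}}
  -\mathbf 1_{\{c_{\alpha'}+c_\beta<2t\}}\bigr|\dd t\le2\gamma\,.
\end{equation}
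Apply this to $Y_k$ and $X_k$, and then to $Y_k$ and $X'_k$.
By~\eqref{eq:init} and~\eqref{eq:vel} we can take $\gamma=\OO(\eps_kt_k)$,
and only fronts $\beta$ with index at least $k-1$ matter. Therefore
\begin{equation}
  \label{eq:F}
  \begin{aligned}
    \mathcal F_k&=\eps_kt_k-\eps_k\tau_k
    -\tfrac12(\eps_k+\eps_k')(T_k-\tau_k)+\OO(\eps_k^3t_k)\\
    &=\eps_k^2\,t_k\,\bigl(y_k-4z_k+\OO(\eps)\bigr)\,.
  \end{aligned}
\end{equation}
For small $\eps$, \eqref{eq:F} gives $\mathcal F_k>0$ if $z_k=\frac18$ and
$\mathcal F_k<0$ if $z_k=\frac38$. Likewise, \eqref{eq:G} gives
$\mathcal G_k<0$ if $y_{k+1}=\frac34$ and $\mathcal G_k>0$ if
$y_{k+1}=\frac54$. None of these cases is compatible with being a fixed
point. Hence $z_k$ and $y_{k+1}$ are interior points, and
$\mathcal F_k=\mathcal G_k=0$ for all $k\ge0$.

\paragraph{No other merging occurs.} We check that $c_\alpha<c_\beta$
whenever $\alpha\prec\beta$ are both alive. Within stage $k$, the gaps
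between consecutive fronts decrease strictly by~\eqref{eq:vel} and vanish
at $\tau_k$ and $T_k$, so they are positive before.

For $t\le4t_k$, by~\eqref{eq:rough}, the front $N_{k+1}$, stage $k$, the
front $N_{k-1}$ and stage $k-2$, when present, lie in this order at mutual
distances at least $t_k/9$. For $t\in[4t_k,2]$, stage $k$ consists of
$Z_k$ alone, whose neighbors are $N_{k\pm1}$. Let $\gamma(t)$ be the gap
between $Z_k$ and one of them. By~\eqref{eq:ode} and~\eqref{eq:cross},
\begin{displaymath}
  |\gamma(t)-\gamma(4t_k)|\le\OO(\eps\,t_k)
  +\OO(\eps^2)\sup_{[4t_k,2]}|\gamma|\,.
\end{displaymath}
As $t_k/9\le\gamma(4t_k)\le2t_k$, the gap remains positive for small
$\eps$.

\paragraph{Conclusion.} Let $d^\beta$ be the jump vector of the front
$\beta$ in~\eqref{eq:LR}. Summing over the fronts alive at time $t$, set
\begin{displaymath}
  u_1(t,x)=-B_\ell-\sum_{x_\beta(t)\ge x}d_1^\beta\,,\qquad
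  u_2(t,x)=B_r+\sum_{x_\beta(t)<x}d_2^\beta\,,\qquad u_3=0\,.
\end{displaymath}
Then $\|u(t)\|_{\BV}=\OO(\eps)$. Each interaction in~\eqref{eq:inter}
takes place at a single point and preserves the total jump, and the
strengths are summable. Hence $u$ is $\Lone$--Lipschitz on $[0,2]$ and
\begin{displaymath}
  \partial_xu=\sum_\beta d^\beta\,\delta_{x_\beta(t)}\,,\qquad
  \partial_tu=-\sum_\beta\dot x_\beta\,d^\beta\,\delta_{x_\beta(t)}\,.
\end{displaymath}
Outside countably many times, the fronts occupy distinct points. Since
$\prec$ is their actual order, the right hand side of~\eqref{eq:ode} equals
$\bar u_1$ at a left going front and $-\bar u_2$ at a right going one.
Thus, for a.e.~$t$, every front has the speed required in~\eqref{eq:LR},
and $u$ is an admissible solution.

The initial datum involves only the fronts $X_k$ and $Y_k$, placed as
in~\eqref{eq:init}, and does not depend on $y_0$. For a.e.~$t$, the
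largest jump of $u_1(t)$ has size $\eps+\OO(\eps^2)$ if $t<T_0$, and
$2\eps+\OO(\eps^2)$ if $t>T_0$. Since $T_0=1-\eps\,y_0$, different values
of $y_0\in[\frac34,\frac54]$ give different solutions. \qed

\end{document}
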